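\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\def\Qp{\mathbb{Q}_p}
\def\ZZ{\mathbb{Z}}
\def\T{\mathsf{T}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Ind{\operatorname{Ind}}
\def\ind{\operatorname{ind}}
\def\rep{\mathsf{rep}}

\title[Blocks of mod $p$ representations in rank one]
{Block decomposition of the category of admissible mod $p$ representations of finite length of a $p$-adic group of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\Qp$, and let $G$ be the group of $F$-points of a simply connected, absolutely almost simple group of $F$-rank one, other than $\SL_2(\Qp)$. We determine the blocks of the category of admissible $\overline{\mathbb F}_p$-representations of $G$ of finite length: two irreducible representations lie in the same block if and only if they have the same central character. In contrast with what happens for $\GL_2(\Qp)$, every block is thus infinite, and no supersingular representation is separated from the principal series. We also prove that an irreducible admissible supersingular representation of $G$ is never finitely presented.
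\end{abstract}

\maketitle

\noindent 2020 Mathematics Subject Classification: 22E50, 11F70

\noindent Keywords and Phrases: Block, Bruhat--Tits tree, Extension, Injective envelope, Supersingular representation

\section{Introduction}

\subsection{}
Let $F$ be a finite extension of $\Qp$ and $G$ the group of $F$-points of a connected reductive group. A \emph{block} of a category of representations of $G$ is an indecomposable direct factor of it. Over the complex numbers, the blocks of the category of smooth representations of finite length are indexed by cuspidal supports (see \cite{Be}). Over $\overline{\mathbb F}_\ell$, with $\ell\neq p$, Drevon and S\'echerre \cite{DS} studied the same question for the inner forms of $\GL_n(F)$. They found that one block may contain several supercuspidal supports.

\subsection{}
We are concerned here with coefficients in $k=\overline{\mathbb F}_p$, and with the category $\rep(G)$ of admissible representations of finite length. For $\GL_2(\Qp)$, the blocks were determined by Pa\v sk\=unas \cite{Pa2,Pa3}. They are finite, they correspond to semisimple Galois representations, and each supersingular representation is alone in its block. This decomposition is the starting point of his description of the $p$-adic Langlands correspondence.

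For other groups of positive semisimple rank, the supersingular representations are in general not classified, and only partial information on the blocks is available. Extensions between principal series were computed by Emerton \cite{Em2} and Hauseux \cite{Ha}. For $\GL_2(F)$ with $F\neq\Qp$, extensions between principal series and some supersingular representations appear in \cite{BP,Hu2}. The centre of the category of \emph{all} smooth representations is known to be small \cite{AS,Do}, and there is an analogous result for solid locally analytic representations \cite{LSW}. These last results do not control the blocks of $\rep(G)$, as the example of $\GL_2(\Qp)$ shows.

\subsection{}
Suppose from now on that $G$ comes from a simply connected, absolutely almost simple group of $F$-rank one. Examples are $\mathrm{SU}(2,1)$ for any quadratic extension of $F$, the group $\SL_2(D)$ for any central division $F$-algebra $D$, and the quaternionic unitary groups of Witt index one. The field $F=\Qp$ is allowed, and $p$ is arbitrary. Given a character $\zeta$ of the centre of $G$, let $\rep(G,\zeta)$ be the full subcategory of $\rep(G)$ made of the representations whose irreducible subquotients have central character $\zeta$. Our main result is the following (see Section \ref{sec7}).

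\begin{theo}\label{main}
If $G$ is not $\SL_2(\Qp)$, then
\[
\rep(G)=\bigoplus_\zeta\rep(G,\zeta)
\]
is the block decomposition of $\rep(G)$.
\end{theo}

No classification of supersingular representations is needed. We do not treat groups that are not simply connected, and the method says nothing in higher rank.

\subsection{}
As in \cite{DS}, the determination of the blocks is reduced to that of the non-zero spaces $\Ext^1$ between irreducible representations. In that paper, these are brought back to a compact mod centre subgroup, where one has projective envelopes, and representations are linked by their occurrence in a common envelope.

In characteristic $p$ we use injective envelopes, for the two maximal compact subgroups $K_0$, $K_{-1}$ of which $G$ is the amalgam. Gluing an injective representation of $K_0$ to one of $K_{-1}$ gives an admissible representation of $G$. This construction is due to Pa\v sk\=unas \cite{Pa1}, and was used for groups of rank one in \cite{HKV}. The gluing is far from unique, and the idea of choosing it so as to force irreducibility goes back to \cite{BP} (see also \cite{Le}). We show that it can be chosen so that a single supersingular subquotient is linked to any finite set of prescribed representations (Proposition \ref{link}). There are three steps:
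\begin{enumerate}
\item we produce many subquotients of compactly induced representations;
\item we prove that a supersingular representation has infinitely many independent relations;
\item we change the gluing so as to give one of these relations a prescribed value.
\end{enumerate}
They occupy Sections \ref{sec4}, \ref{sec5} and \ref{sec6} respectively.

\subsection{}
Call \emph{weight} an irreducible representation of a maximal compact subgroup of $G$. The first step is the following result (Proposition \ref{connect}).

\begin{prop}
Suppose that $G\neq\SL_2(\Qp)$. If $\rho$ and $\tau$ are weights with the same central character, the compact induction of $\tau$ is a subquotient of that of $\rho$.
\end{prop}

The tool is the cohomology of the unipotent radical of a minimal parabolic subgroup, in the form introduced by Emerton \cite{Em2} and Heyer \cite{Hey}.

\subsection{}
The second step gives the following (Corollary \ref{relations}).

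\begin{theo}
If $G\neq\SL_2(\Qp)$, no irreducible admissible supersingular representation of $G$ is finitely presented.
\end{theo}

For $\GL_2(F)$ with $F\neq\Qp$, this is due to Schraen \cite{Sc} and Wu \cite{Wu}, building on Hu \cite{Hu1}. Like them, we study the part of the representation carried by half of the tree. Their explicit construction of invariant vectors is replaced by a purity argument, which allows non-abelian unipotent radicals.

\section{Notation}

\subsection{}
All representations are smooth, on $k$-vector spaces. We write $\ind$ for compact induction to $G$, and $C(H)$ for the space of locally constant $k$-valued functions on a compact group $H$. Subquotients and extensions of admissible representations are admissible, and a non-zero admissible representation has an irreducible subrepresentation. Irreducible representations of $G$ are always assumed admissible. Their endomorphisms are scalar.

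\subsection{}
Let $S$ be a maximal split torus of $G$, let $M$ be its centraliser, and let $P=MU$ and $P^-=MU^-$ be the two parabolic subgroups with Levi factor $M$. The roots of $S$ in $U$ are $\alpha$ and possibly $2\alpha$. The group $G$ is generated by $U$ and $U^-$, so its only finite-dimensional irreducible representation is the trivial one. Put
\[
d=\dim_{\Qp}U .
\]
We assume throughout that $d\geqslant2$, that is, $G\neq\SL_2(\Qp)$.

Let $M^0$ be the maximal compact subgroup of $M$ and $M_1$ its pro-$p$ radical. The quotient $M^0/M_1$ is abelian of order prime to $p$. Irreducible representations of $M$ are finite-dimensional.

\subsection{}
We refer to \cite{Ti} for what follows. Let $(x_n)_{n\in\ZZ}$ be the vertices of the apartment of $S$ in the tree of $G$. Let $K_n$ be the stabiliser of $x_n$ and $U_n=U\cap K_n$, the numbering being such that $U_n\supset U_{n+1}$. Each vertex is $ux_n$ for a unique $n$ and a unique $u\in U/U_n$. We have $G=PK_n$ and $P\cap K_n=M^0U_n$.

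Put $I=K_0\cap K_{-1}$. Its pro-$p$ radical is $I_1=U_0M_1(U^-\cap I)$, and $G$ is the amalgam of $K_0$ and $K_{-1}$ over $I$.

Fix $s\in K_0$ and $s'\in K_{-1}$ normalising $S$ and acting as reflections on the apartment. Then $t=ss'$ sends $x_n$ to $x_{n+2}$ and generates $M/M^0$. Fix also $z\in S$ with $\alpha(z)=p^b$ for some integer $b\geqslant1$. It is central in $M$ and lies in $t^mM^0$ for some $m\geqslant1$. In particular $t^m$ fixes every character of $M^0$.

\subsection{}
On the $I_1$-invariants of a representation of $G$, let $\T_s$ and $\T_{s'}$ be the Hecke operators of $s$ and $s'$. Thus $\T_s=\sum_{u\in U_0/U_1}us$, and
\[
\T=\T_s\T_{s'}=\sum_{u\in U_0/U_2}ut .
\]
We identify the characters of $I$ with those of $M^0$. The following is in \cite{CL}.

\begin{fact}\label{weights}
\begin{enumerate}
\item If $\sigma$ is a weight of $K_0$, then $U_1$ acts trivially on it, and both $\sigma^{U_0}$ and $\sigma_{U_0}$ are lines. We write $v_\sigma$ for a basis of $\sigma^{U_0}$, and call the character of $M^0$ on this line the character of $\sigma$.
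\item For each character $\chi$ of $M^0$ there is a weight of character $\chi$, called \emph{large}, with the following property: if $w$ is an $I$-eigenvector and $\T_sw$ is non-zero of character $\chi$, then $\T_sw$ generates this weight. Any other weight of character $\chi$ is one-dimensional.
\item If $w$ is an $I$-eigenvector, then $\T_{s'}^2w$ is a multiple of $\T_{s'}w$.
\end{enumerate}
\end{fact}

Whatever is said of $x_0$ applies to any $x_n$ after renumbering, and we use this freely.

\section{Preliminaries and a first decomposition}

\subsection{}
The centre of $G$ is finite. Let $Z$ be its prime-to-$p$ part. The $p$-part acts trivially on irreducible representations, and any representation is the direct sum of its $Z$-isotypic components. This gives the decomposition of Theorem \ref{main}.

Say that two irreducible representations are \emph{equivalent} if they are joined by a chain of non-split extensions between irreducible representations. By the d\'evissage of \cite[Section 3]{DS}, which is valid in any characteristic, the equivalence classes are the sets of irreducible objects of the blocks. We therefore have to prove that two irreducible representations with the same central character are equivalent.

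From now on we fix a character $\zeta$ of $Z$. Unless they are only used for twisting, all representations, weights and characters are assumed to restrict to a multiple of $\zeta$ on $Z$.

\subsection{}
For a representation $X$ of $P$, put
\[
L^i(X)=\varinjlim_{n\to-\infty}H^i(U_n,X),
\]
the transition maps being corestrictions. This is a representation of $M$. The functors $L^i$ give long exact sequences and commute with filtered colimits. The operator $\T$ extends to $H^i(U_0,X)$ as the action of $t$ followed by corestriction, and $L^i(X)=H^i(U_0,X)[\T^{-1}]$, with $t$ acting by $\T$.

The $U_n$ are Poincar\'e duality groups of dimension $d$ (\cite{La}), so $L^i=0$ for $i>d$. Corestriction on $H^i(-,k)$ is dual to restriction on $H^{d-i}(-,k)$. It is thus bijective for $i=d$, and for $i<d$ it vanishes from $U_n$ to $U_{n-j}$ when $j$ is large. Hence $L^i(k)=0$ for $i<d$, and $\delta=L^d(k)$ is a character of $M$, trivial on $Z$.

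The next computations are well known (see \cite{Em2,Ha,Hey}).

\begin{lemm}\label{compute}
\begin{enumerate}
\item Let $\sigma$ be a finite-dimensional representation of $K_0$, and let $X^+\subset\ind\sigma$ be the sum of the $k[U_0]t^j\sigma$ for $j\geqslant0$. Then $H^i(U_0,X^+)=k[\T]\otimes H^i(U_0,\sigma)$, and $L^i(\ind\sigma)$ is compactly induced from the representation $H^i(U_0,\sigma)$ of $M^0$.
\item Let $Y$ be a representation of $M$. Then $L^i(\Ind_P^GY)$ is the conjugate $Y^s$ for $i=0$, is zero for $0<i<d$, and is $Y\otimes\delta$ for $i=d$.
\end{enumerate}
\end{lemm}

\begin{proof}
The space $k[U_0]t^j\sigma$ is induced from $U_{2j}$, so the first formula is Shapiro's lemma. Every vector of $\ind\sigma$ is moved into $X^+$ by a power of $t$. So $\T$ is locally nilpotent on the cohomology of the quotient by $X^+$, and (1) follows.

For (2), use the Bruhat sequence $0\to C_c^\infty(U,Y^s)\to\Ind_P^GY\to Y\to0$. Its first term is acyclic for every $U_n$, with $L^0$ equal to $Y^s$.
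\end{proof}

\subsection{}
An irreducible representation of $G$ is \emph{supersingular} if it is not a subquotient of any $\Ind_P^G\psi$ with $\psi$ irreducible. We use two results from the literature.

\begin{fact}[\cite{AHHV}]\label{class}
The representation $\Ind_P^G\psi$ is irreducible unless $\psi$ is trivial. In that case it has length two: it contains the trivial representation, and the quotient is the Steinberg representation, whose restriction to $P$ is $C_c^\infty(U)$.
\end{fact}

\begin{fact}[\cite{Em1}, Theorem 4.4.6; \cite{Em2}; \cite{Vi}]\label{adj}
If $X$ is admissible, then $L^0(X)$ is the ordinary part of $X$. It is a union of finite-dimensional representations of $M$, and for every finite-dimensional representation $Y$ of $M$ we have
\[
\Hom_G(\Ind_{P^-}^GY,X)\simeq\Hom_M(Y,L^0(X)).
\]
\end{fact}

In particular, $L^0(V)=0$ when $V$ is supersingular, and $\T$ is then nilpotent on $V^{I_1}$.

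\begin{lemm}\label{ns}
Let $X$ be admissible.
\begin{enumerate}
\item If $X$ has no supersingular subquotient, then $L^1(X)=0$.
\item The irreducible subrepresentations of $X$ are all supersingular if and only if $X^G=0$ and $\T$ is nilpotent on $X^{I_1}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $d\geqslant2$, assertion (1) holds for irreducible $X$ by Lemma \ref{compute} and Fact \ref{class}. In general, Zorn's lemma gives a subrepresentation $X'$ maximal with $L^1(X')=0$. The quotient $X/X'$ can have no irreducible subrepresentation, so it is zero.

If $\T$ is not nilpotent on $X^{I_1}$, then $L^0(X)\neq0$, and Fact \ref{adj} gives a non-supersingular subrepresentation. Conversely, in a principal series or in the Steinberg representation, the functions supported on $PsU_0$ and invariant under $U_0$ are $I_1$-invariant, and $\T$ acts bijectively on them.
\end{proof}

\subsection{}
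Call a representation of $G$ \emph{bi-injective} if it is admissible and its restrictions to $K_0$ and $K_{-1}$ are injective. The next lemma is a variant of the construction of \cite{Pa1,BP,HKV}.

\begin{lemm}\label{embed}
Let $X$ be a representation of $G$, let $W\subset X$ be an admissible subrepresentation and let $C\subset X$ be a finite-dimensional subspace. There are a bi-injective representation $\Omega$ containing $W$ and a linear injection $e:W+C\to\Omega$, equal to the identity on $W$, such that $e(hv)=he(v)$ whenever $h\in K_0\cup K_{-1}$ and $v,hv\in C$.
\end{lemm}

\begin{proof}
Let $X_I$ be the $I$-span of $W+C$. For $n=0,-1$, the $K_n$-span of $X_I$ is admissible, so it embeds in a sum $\Omega_n$ of finitely many copies of $\Ind_Z^{K_n}\zeta$. Choose the numbers of copies so that $\Omega_0$ and $\Omega_{-1}$ are isomorphic over $I$.

Each $\Omega_n$ is the direct sum of an $I$-injective envelope of $X_I$ and of a complement. The two complements are injective with isomorphic socles, hence isomorphic. So there is an $I$-isomorphism $\Omega_0\simeq\Omega_{-1}$ compatible with the embeddings of $X_I$. It defines an action of the amalgam $G$.
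\end{proof}

Every element of $G$ is a product of elements of $K_0\cup K_{-1}$. So, by taking $C$ large, we can make $e$ preserve any given finite list of identities $\sum a_jv_j=0$ with $a_j\in k[G]$.

\subsection{}
We end this section with a criterion for equivalence.

\begin{lemm}\label{split}
Let $X$ be admissible and let $\pi\subset X$ be irreducible. If $\Ext^1_G(\pi',\pi)=0$ for every irreducible subquotient $\pi'$ of $X/\pi$, then $\pi$ is a direct summand of $X$.
\end{lemm}

\begin{proof}
Let $X'$ be maximal among the subrepresentations meeting $\pi$ trivially. The socle of $X/X'$ is $\pi$. An irreducible subrepresentation of $X/(X'\oplus\pi)$ would therefore give a non-split extension.
\end{proof}

\begin{lemm}\label{criterion}
Let $V$ be supersingular, and let $\psi$ be an irreducible subquotient of $L^1(V)$. Then $V$ is equivalent to every irreducible subquotient of $\Ind_{P^-}^G\psi$.
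\end{lemm}

\begin{proof}
Let $\mathfrak b$ be the block of $\psi$ in the category of finite-dimensional representations of $M$. Let $\mathscr C$ be the set of irreducible subquotients of the $\Ind_{P^-}^G\psi'$, for $\psi'\in\mathfrak b$ irreducible. By Fact \ref{adj} and Lemma \ref{compute}, parabolic induction is fully faithful, so it preserves indecomposability. Hence the members of $\mathscr C$ are all equivalent.

Suppose that $\Ext^1_G(\pi',V)=0$ for all $\pi'\in\mathscr C$. Embed $V$ in a bi-injective $\Omega$. Let $X/V$ be the largest subrepresentation of $\Omega/V$ whose irreducible subquotients lie in $\mathscr C$. Then $X=V\oplus X'$ by Lemma \ref{split}. The quotient $\Omega/X$ has no subrepresentation in $\mathscr C$, so the $\mathfrak b$-component of $L^0(\Omega/X)$ is zero by Fact \ref{adj}. Thus the $\mathfrak b$-component of $L^0(\Omega/V)$ comes from $L^0(X')$, hence from $L^0(\Omega)$.

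As $L^1(\Omega)=0$, the module $L^1(V)$ is the cokernel of $L^0(\Omega)\to L^0(\Omega/V)$. Its $\mathfrak b$-component is therefore zero, a contradiction.
\end{proof}

\section{Compactly induced representations}\label{sec4}

\subsection{}
Let $X$ be a representation of $G$. An $M^0$-eigenvector $v\in L^0(X)$ is called \emph{free} if it generates an infinite-dimensional representation of $M$, that is, if the $t^jv$ are linearly independent. An eigenvector in $X^{U_0}$ is free if its image in $L^0(X)$ is.

\begin{lemm}\label{free}
Let $\tau$ be a weight of some $K_n$, of character $\chi$.
\begin{enumerate}
\item A morphism $\ind\tau\to X$ sending $v_\tau$ to a free vector is injective.
\item If $v\in L^0(X)$ is free of character $\chi$, there is an embedding $\ind\tau\to X$ that sends $L^0(\ind\tau)$ into the $M$-span of $v$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may assume $n=0$. A non-zero subrepresentation of $\ind\tau$ meets the space $X^+$ of Lemma \ref{compute}, hence meets $(X^+)^{U_0}=k[\T]v_\tau$. This proves (1).

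For $j$ large, $t^jv$ is represented by an $M^0$-eigenvector $w_0\in X^{U_0}$. For $l$ large, $t^lw_0$ is fixed by $U_{2l}M_1(U^-\cap I)$, so that $\T^lw_0$ is fixed by $I_1$. We thus find an $I$-eigenvector $w$, representing a translate of $v$, such that $\T w$ has character $\chi$.

If $\tau$ is large, it is generated by $\T w=\T_s\T_{s'}w$, and we conclude by (1). Otherwise $\tau$ is a character of $K_0$, and $\T_{s'}w$ has character $\chi$. The vector
\[
w'=\sum_{g\in K_0/I}\tau(g)^{-1}g\,\T_{s'}w=\T_{s'}w+\tau(s)^{-1}\T w
\]
transforms under $K_0$ by $\tau$. By Fact \ref{weights}(3), we have $\T w'=c\T w+\tau(s)^{-1}\T^2w$ for some $c\in k$. So $w'$ is free, and we conclude by (1) again.
\end{proof}

\begin{lemm}\label{const}
Let $N\subset L^0(X)$ be an $M$-submodule, finitely generated over $k[z^{\pm1}]$. Let $\tau$ be a weight whose character $\chi$ is a constituent of the $M^0$-module $N\otimes_{k[z]}k(z)$. Then $\ind\tau$ embeds in the quotient of $X$ by a finitely generated subrepresentation.
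\end{lemm}

\begin{proof}
We argue by induction on the rank of $N$. The space $N\otimes k(z)$ contains an $M^0$-eigenvector. Clearing denominators, we get a free eigenvector $v\in N$, of character $\chi'$ say.

If $\chi$ is conjugate to $\chi'$ by a power of $t$, apply Lemma \ref{free} to a translate of $v$. Otherwise, use that lemma to embed $\ind\tau'$ in $X$, where $\tau'$ has character $\chi'$. The image of $N$ in $L^0(X/\ind\tau')$ has smaller rank. Only conjugates of $\chi'$ have been removed, so $\chi$ still occurs in it.
\end{proof}

\subsection{}
The next lemma rests on the comparison between compact and parabolic induction (compare \cite{He}).

\begin{lemm}\label{theta}
Let $\sigma$ be a large weight of $K_0$. There is an injective endomorphism $\theta$ of $\ind\sigma$ such that:
\begin{enumerate}
\item $\theta(v_\sigma)=\T^lv_\sigma$ for some $l\geqslant1$;
\item $L^i(\theta)$ is zero for $0<i<d$, and is bijective for $i=d$.
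\end{enumerate}
\end{lemm}

\begin{proof}
Let $\chi$ be the character of $\sigma$. The vector $\T^mv_\sigma$ is free and generates $\sigma$, so it defines an injective endomorphism $\theta_0$.

Let $Y$ be such that $Y^s$ is compactly induced from the character $\chi$ of $M^0$, with canonical generator $y_0$. For $y\in Y^s$, let $f_y\in\Ind_P^GY$ be the function supported on $PsU_0$ and equal to $y$ on $sU_0$. It is $I_1$-invariant, and $\T f_y=f_{ty}$. For $j\geqslant0$, the function attached to $t^{-mj}y_0$ is thus free and generates $\sigma$. It defines an embedding $\iota_j:\ind\sigma\to\Ind_P^GY$, and $\iota_j=\iota_{j+1}\theta_0$.

These functions generate $C_c^\infty(U,Y^s)$ under $P$, hence $\Ind_P^GY$ under $G$. So $\Ind_P^GY$ is the colimit of $\ind\sigma$ along $\theta_0$.

Now apply Lemma \ref{compute}. For $0<i<d$, the finitely generated $M$-module $L^i(\ind\sigma)$ vanishes in the colimit, so it is killed by a power of $\theta_0$. For $i=d$, both $L^d(\ind\sigma)$ and the colimit are free of rank one over $k[t^{\pm1}]$. Hence $L^d(\iota_j)$ is surjective, and so bijective, for $j$ large. It follows that $L^d(\theta_0)$ is bijective. Take for $\theta$ a high power of $\theta_0$.
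\end{proof}

\subsection{}
Given characters $\chi$, $\chi'$ of $M^0$, write $\chi\to\chi'$ if there is an $n$ such that $\chi'$ is a constituent of $H^1(U_n,\sigma)$, where $\sigma$ is the large weight of $K_n$ of character $\chi$.

\begin{lemm}\label{graph}
Any character of $M^0$ is joined to any other, and to itself, by a non-empty chain of arrows.
\end{lemm}

\begin{proof}
Recall that all these characters extend $\zeta$. Let $\Lambda_n$ be the image of $U_n$ in the $F$-vector space $U/U_{2\alpha}$, where $U_{2\alpha}$ is the root subgroup of $2\alpha$ (trivial if $2\alpha$ is not a root). The element of the split torus of the adjoint group on which $\alpha$ takes the value $p$ translates the apartment by an integer $a\geqslant1$. So $p\Lambda_n=\Lambda_{n+a}$ for all $n$.

Suppose first that $a\geqslant2$. Let $\sigma$ be a weight of $K_{n-1}$, of character $\chi$. The line $\sigma^{U_{n-1}}$ gives a map
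\[
\Hom(U_{n-1},k)\otimes\chi\longrightarrow H^1(U_{n-1},\sigma).
\]
Its kernel consists of homomorphisms trivial on $U_n$, because $U_n$ acts trivially on $\sigma$. Since $p$ kills $\Lambda_{n-1}/\Lambda_{n+1}$, every homomorphism $\Lambda_n/\Lambda_{n+1}\to k$ extends to $U_{n-1}$. Therefore $\chi\to\chi\beta$ for every $\chi$, every $n$ and every constituent $\beta$ of $\Hom(\Lambda_n/\Lambda_{n+1},k)$.

Consider an element of $M^0$, of finite order prime to $p$, which is killed by all these $\beta$. It acts trivially on $U/U_{2\alpha}$, hence on the Lie algebra of $U$, which is generated by the root space of $\alpha$. By duality it acts trivially on the Lie algebra of $U^-$, so it is central. The $\beta$ thus generate the finite group of characters of $M^0/Z$, and we are done.

Suppose now that $a=1$. By the tables of \cite[Section 4]{Ti}, this happens only when $G=\SL_2(F)$ with $F$ unramified over $\Qp$. Put $q=p^d$, and let $\chi_r$ be the character $\mathrm{diag}(x,x^{-1})\mapsto\bar x^r$. The large weights are the $\sigma_r=\bigotimes_i(\mathrm{Sym}^{r_i})^{\mathrm{Fr}^i}$, where $1\leqslant r=\sum r_ip^i\leqslant q-1$.

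Identify $U_0$ with the Witt vectors of $\mathbb F_q$, with first coordinates $\xi_0,\xi_1$. Then $\sigma_r$ is the span, in $C(U_0)\otimes\chi_r$, of the monomials $\prod_i\xi_0^{j_ip^i}$ with $j_i\leqslant r_i$. Moreover $H^1(U_0,\sigma_r)$ is the space of $U_0$-invariants of the quotient. A non-zero invariant is given by $\xi_0^{(r_i+1)p^i}$ if $r_i<p-1$. If $r_i=p-1$, one is given by $\xi_1^{p^i}$, since a translation changes $\xi_1$ by a polynomial in $\xi_0$ of degree at most $p-1$. In both cases we get
\begin{equation}\label{move}
\chi_r\to\chi_{r-2(r_i+1)p^i}\qquad(0\leqslant i\leqslant d-1).
\end{equation}

It is enough to join $\chi_r$ to $\chi_{r-2p}$. If $r_0=p-1$, take $i=0$. If $r_1=0$, take $i=1$. Otherwise $i=0$ leads to $r'=r-2(r_0+1)$, with digits $p-2-r_0$, $r_1-1$, $r_2,\dots$ If $r'\neq0$, apply \eqref{move} to $r'$ with $i=0$. If $r'=0$, then $r=2p-2$, and applying \eqref{move} to $q-1$ with $i=d-1$ leads to $\chi_{-2}=\chi_{r-2p}$.
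\end{proof}

\begin{prop}\label{connect}
Let $\tau$ be a weight.
\begin{enumerate}
\item For every weight $\rho$, the representation $\ind\tau$ embeds in a quotient of $\ind\rho$.
\item The representation $\ind\tau$ embeds in a finitely presented representation $\Pi$, generated by a weight, such that $L^d(\Pi)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\chi\to\chi'$, by means of the large weight $\sigma$. Let $\Pi_\sigma$ be the cokernel of the endomorphism $\theta$ of Lemma \ref{theta}. Then $L^d(\Pi_\sigma)=0$. Since $d\geqslant2$, we have $L^1(\theta)=0$, so the finitely generated $k[z^{\pm1}]$-module $L^0(\Pi_\sigma)$ maps onto $L^1(\ind\sigma)$. By Lemmas \ref{compute} and \ref{const}, the compact induction of any weight of character $\chi'$ embeds in a finitely presented quotient of $\Pi_\sigma$.

Every character is the end of an arrow, and $L^d$ is right exact. This proves (2). By Lemma \ref{free}, $\ind\rho$ contains the compact induction of every weight with the same character as $\rho$. Assertion (1) follows by going along a chain given by Lemma \ref{graph}.
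\end{proof}

\subsection{}
The following result is what will link principal series to supersingular representations.

\begin{prop}\label{degree2}
Let $\psi$ be an irreducible representation of $M$. There are an admissible representation $W$, a weight $\tau$ of $K_0$ and a morphism $\varphi:\ind\tau\to W$ such that $\psi$ is a subquotient of the image of $L^2(\varphi)$.
\end{prop}

\begin{proof}
Let $Y$ be the injective envelope of $\psi\delta^{-1}$ among the representations of $M$ on which $z$ acts by the same scalar. Since $M/z^{\ZZ}$ is compact, $Y$ is admissible and its restriction to $M^0$ is injective. Put $W_0=\Ind_P^GY$.

Let $\tau$ be a weight of $K_0$. By Shapiro's lemma, the Hochschild--Serre spectral sequence and Poincar\'e duality for $U_0$, the cup product gives an isomorphism
\begin{equation}\label{cup}
\Ext^{d-2}_{K_0}(\tau,W_0)\simeq\bigl(H^{d-2}(U_0,\tau^*)\otimes Y\bigr)^{M^0}\simeq\Hom_{M^0}(H^2(U_0,\tau),Y\otimes\delta).
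\end{equation}

We claim that $\tau$ can be chosen so that this space is non-zero. Let $\chi$ be a character of $M^0$ contained in $\psi$. As $U_0$ has cohomological dimension $d\geqslant2$, the space $H^2(U_0,k)$ has a constituent $\beta$. The restriction of $\Ind_I^{K_0}\chi\beta^{-1}$ to $M^0U_0$ has $\chi\beta^{-1}$ as a direct summand. So $\chi$ occurs in $H^2(U_0,\tau)$ for some irreducible subquotient $\tau$ of this induced representation. The claim follows, since $Y\otimes\delta$ is injective and contains $\chi$.

Define $W_{i+1}=\Omega_i/W_i$, where $\Omega_i$ is bi-injective and contains $W_i$, and put $W=W_{d-2}$. A non-zero class in \eqref{cup} is represented by a $K_0$-morphism $\tau\to W$, that is, by a morphism $\varphi:\ind\tau\to W$. Using the connecting maps, form
\[
L^2(\ind\tau)\longrightarrow L^2(W)\longrightarrow L^d(W_0)=Y\otimes\delta .
\]
On $H^2(U_0,\tau)$ this is, up to sign, the cup product with our class. It is therefore a non-zero $M$-morphism, and its image contains the socle $\psi$ of $Y\otimes\delta$.
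\end{proof}

\section{Presentations of supersingular representations}\label{sec5}

\subsection{}
Let $X$ and $X'$ be finite-dimensional representations of $K_0$ and $K_{-1}$, and let $X_I$ be a representation of $I$ embedded in both. They define a $G$-equivariant coefficient system on the tree. Let $V$ be its homology in degree $0$, that is, the cokernel of $\ind X_I\to\ind X\oplus\ind X'$.

\begin{prop}\label{purity}
If $L^0(V)=0$, then $V$ is finite-dimensional.
\end{prop}

\begin{proof}
The transition maps of the coefficient system are injective. By considering an extremal edge in the support of a chain, one sees that every subtree has zero $H_1$ and that its $H_0$ embeds in $V$. Let $V^+\subset V$ be the $H_0$ of the half-tree with vertices $ux_n$, for $u\in U_0$ and $n\geqslant0$. It is stable under $U_0$ and $t$.

Let $A=k[[U_0]]$. This is a noetherian local domain, with maximal ideal $\mathfrak m$, and $\Ext^j_A(k,A)=0$ for $j<d$. Let $\phi$ be the endomorphism of $A$ given by conjugation by $t$. The ring $A$ is finite and free over $\phi(A)$. We write $\phi^*$ for extension of scalars along $\phi$, and $N_0$ for the linear dual of $V^+$.

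Suppose that $V$ is infinite-dimensional. We reach a contradiction in four steps.

\emph{Step 1: $N_0$ is finitely generated.} By Shapiro's lemma, the $U_0$-cohomology of the spaces of $0$-chains and of $1$-chains on the half-tree is finitely generated over $k[\T]$. Hence so is $(V^+)^{U_0}$. As $L^0(V)=0$, this space is finite-dimensional and $\T$ is nilpotent on it. By Nakayama's lemma, $N_0$ is a finitely generated $A$-module.

\emph{Step 2: $N_0$ has dimension $\kappa\geqslant2$.} Let $d_1$ and $d_2$ be the dimensions over $\Qp$ of the root spaces of $\alpha$ and $2\alpha$. Put $\epsilon=1$ if $d_2=0$, and $\epsilon=2$ otherwise. Let $V_n^+$ be the $H_0$ of the ball of radius $2mn$ about $x_0$ in the half-tree.

The spaces $X$ and $X'$ are not both equal to $X_I$, since $V$ is infinite-dimensional. Counting the vertices in the last two layers of the ball, we get a constant $c>0$ such that
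\[
\dim V_n^+\geqslant c\,[U_0:z^nU_0z^{-n}]=c\,p^{bn(d_1+2d_2)} .
\]

Let $\Gamma$ be a uniform open normal subgroup of $U_0$. The element $z$ multiplies the two root spaces by $p^b$ and $p^{2b}$. So $V_n^+$ is fixed by $\Gamma^{p^l}$ with $l=\epsilon bn+O(1)$. On the other hand, the $dp^l$-th power of the maximal ideal of $k[[\Gamma]]$ kills $k[\Gamma/\Gamma^{p^l}]$. By Hilbert--Samuel theory (see \cite[Section 5]{AB}), the $\Gamma^{p^l}$-invariants of $V^+$ have dimension $O(p^{l\kappa})$.

Thus $\epsilon\kappa\geqslant d_1+2d_2$. If $d_2=0$, this gives $\kappa\geqslant d\geqslant2$. Otherwise it gives $2\kappa\geqslant3$.

\emph{Step 3: $N=\Hom_A(N_0,A)$ is non-zero, and $\phi^*N\simeq N$.} The translates under $U_0t$ of the half-tree are disjoint half-trees, which cover it up to finitely many vertices and edges. So the natural map $\Ind_{U_2}^{U_0}(tV^+)\to V^+$ has finite-dimensional kernel and cokernel. The same holds for its dual $N_0\to\phi^*N_0$. Consequently
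\begin{equation}\label{etale}
\phi^*\Ext^j_A(N_0,A)\simeq\Ext^j_A(N_0,A)\qquad\text{for } j\leqslant d-2 .
\end{equation}

Take $j=d-\kappa$, for which this module is non-zero (\cite[Section 5]{AB}). Let $\mathfrak a\subset\mathfrak m$ be the two-sided ideal generated by the entries of a minimal presentation of it. Applying $\phi^*$ to a minimal presentation gives a minimal presentation. So \eqref{etale} implies $\mathfrak a=A\phi^n(\mathfrak a)A$ for all $n$. Any given power of $\mathfrak m$ contains $\phi^n(\mathfrak m)$ for $n$ large, whence $\mathfrak a=0$. The module is therefore free. It would be torsion if $j>0$, so $j=0$.

\emph{Step 4: $N=0$.} We have $N=\Hom_{U_0}(C(U_0),V^+)$, where $U_0$ acts on $C(U_0)$ by left translations, and $A$ acts on $N$ through right translations. For $g\in N$, let $\Phi(g)$ be the composite
\[
C(U_0)=\Ind_{U_2}^{U_0}(tC(U_0))\longrightarrow\Ind_{U_2}^{U_0}(tV^+)\longrightarrow V^+ .
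\]
The isomorphism \eqref{etale} for $j=0$ is the linearisation of $\Phi$. So $\Phi^n(N)$ generates $N$ over $A$ for every $n$. By construction,
\[
\Phi^n(g)(1_{uU_{2n}})=ut^ng(1)\quad(u\in U_0),\qquad \Phi^n(g)(1)=\T^ng(1).
\]

Since $\T$ is nilpotent on $(V^+)^{U_0}$, the second formula shows that every element of $N$ kills the constant functions. The first formula then shows that $\Phi^n(N)$ kills all functions invariant on the right by $U_{2n}$. Given $\xi\in C(U_0)$, all right translates of $\xi$ have this invariance for $n$ large. So $N$ kills $\xi$. Thus $N=0$, contradicting Step 3.
\end{proof}

\subsection{}\label{balls}
Let $V$ be an irreducible representation and $v\in V$ a non-zero vector. Put $H_n=K_0$ for $n$ even and $H_n=K_{-1}$ for $n$ odd. Let $X_0$ be the $H_0$-span of $v$, and let $X_n$ be the $H_n$-span of $X_{n-1}$. These finite-dimensional spaces exhaust $V$.

For $n\geqslant1$, the space $X_{n-1}$ is stable under $H_{n+1}$. We define the representation of \emph{new relations}
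\[
R_n=\ker\bigl(\Ind_I^{H_{n+1}}(X_n/X_{n-1})\longrightarrow X_{n+1}/X_{n-1}\bigr).
\]

\begin{coro}\label{relations}
If $V$ is supersingular, then $R_n\neq0$ for infinitely many $n$, and $V$ is not finitely presented.
\end{coro}

\begin{proof}
Let $V_n$ be the $H_0$ of the coefficient system given by $X_n$ for $H_n$, and by $X_{n-1}$ for $H_{n+1}$ and for $I$. A morphism from $V_n$ to a representation $Y$ is the same as an $H_n$-linear map $f:X_n\to Y$ which is $H_{n+1}$-linear on $X_{n-1}$. We thus have surjections $V_n\to V_{n+1}$, with colimit $V$. By Proposition \ref{purity}, $V_n\to V$ is never an isomorphism. In particular $V$ is not finitely presented.

Suppose that $R_n=0$, and let $h_i$ be representatives of $H_{n+1}/I$. A relation $\sum h_iw_i=0$ with $w_i\in X_n$ then forces all the $w_i$ to lie in $X_{n-1}$. So any $f$ as above extends to $X_{n+1}$ by $\sum h_iw_i\mapsto\sum h_if(w_i)$, and $V_n\to V_{n+1}$ is an isomorphism. This cannot hold for all large $n$.
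\end{proof}

\section{Changing the gluing}\label{sec6}

\subsection{}
Let $\Omega$ be bi-injective, let $H$ be one of $K_0$, $K_{-1}$, and let $\gamma$ be an $I$-automorphism of $\Omega$. Let $h\in H$ act by $\gamma h\gamma^{-1}$, and leave the action of the other group unchanged. This defines a new bi-injective representation of $G$, with the same restriction to $I$. We call it a \emph{modification} of $\Omega$, and write $g*v$ for the new action.

The modification is \emph{trivial} on a subspace if $\gamma$ is the identity on it. If it is trivial on a subrepresentation $W$, then $W$ remains a subrepresentation, with the same action.

We use the following remark constantly. Given finitely many $a\in k[G]$ and $v\in\Omega$, there is a finite-dimensional subspace $C\subset\Omega$ such that $a*v=av$ for every modification trivial on $C$. Indeed, write the elements of $G$ involved as words in $K_0\cup K_{-1}$, and put all the intermediate vectors in $C$.

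\subsection{}
The next lemma shows that the socle of an admissible representation is controlled by finitely many identities.

\begin{lemm}\label{witness}
Let $Q$ be admissible. Let $V_1,\dots,V_r$ be its irreducible subrepresentations up to isomorphism, and fix a non-zero $v_j\in V_j$ for each $j$. There is a finite subset $\mathscr A$ of $k[G]$ such that, for every non-zero $w\in Q^{I_1}$, one has $aw=f(v_j)$ for some $a\in\mathscr A$, some $j$ and some non-zero $f\in\Hom_G(V_j,Q)$.
\end{lemm}

\begin{proof}
Let $B\subset Q^{I_1}$ be a non-zero subspace. Choose $a\in k[G]$ such that $aB$ is non-zero of minimal dimension. Every element of $k[G]$ is then either zero or injective on $aB$. So all non-zero vectors of $aB$ have the same annihilator.

The representation generated by one of them contains some $V_j$. After multiplying $a$ on the left, we may thus assume that this annihilator is that of $v_j$. Every non-zero vector of $aB$ then has the form $f(v_j)$. Start from $B=Q^{I_1}$, replace $B$ by $B\cap\ker a$, and repeat.
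\end{proof}

\subsection{}
We now prescribe the value of a relation. Let $\Omega$ be bi-injective, let $W$ be a subrepresentation and put $Q=\Omega/W$. Suppose given an equivariant embedding $\iota_\rho:\rho\to\Omega$ for each weight $\rho$ of $K_0$ or of $K_{-1}$.

\begin{lemm}\label{hit}
Let $V\subset Q$ be supersingular, let $v\in V$ be non-zero, and let $Y\subset Q$ be a subrepresentation with $V\cap Y=0$. Let $C\subset\Omega$ be finite-dimensional. There are an element $a\in k[G]$ and a modification of $\Omega$, trivial on $C$ and on the preimage of $Y$, such that $av=0$ and $a*v$ is the image in $Q$ of a non-zero vector of some $\iota_\rho(\rho)$.
\end{lemm}

\begin{proof}
Enlarge $C$ so that it is $I$-stable and contains $\Omega^{I_1}$ and all the $\iota_\rho(\rho)$. Let $\bar C$ be its image in $Q$. The space $V\cap(Y+\bar C)$ is finite-dimensional. With the notation of Paragraph \ref{balls}, Corollary \ref{relations} gives an $n$ such that $X_{n-1}$ contains this space and $R_n\neq0$. Put $H=H_{n+1}$.

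Let $\rho$ be an irreducible quotient of $R_n$. As $\Omega$ is $H$-injective, the composite $R_n\to\rho\to\Omega$ extends to an $H$-morphism
\[
\lambda:\Ind_I^H(X_n/X_{n-1})\longrightarrow\Omega .
\]
Let $B\subset\Omega$ be the preimage of $Y+\bar C+X_{n-1}$. By the choice of $n$, the space $X_n/X_{n-1}$ embeds in $\Omega/B$. So the restriction of $\lambda$ to $X_n/X_{n-1}$ extends to an $I$-endomorphism $\varepsilon$ of $\Omega$ that vanishes on $B$.

The map $1-\varepsilon$ is injective, being the identity on $\Omega^{I_1}$. It is bijective, since it preserves the finite-dimensional spaces of invariants under the open subgroups of $I$. Modify the action of $H$ by means of $\gamma=(1-\varepsilon)^{-1}$. This modification is trivial on $B$.

Each $w\in X_n$ can be written $a_wv$, where $a_w$ is a linear combination of products $h_n\cdots h_0$ with $h_i\in H_i$. When $H_i=H$, we have $i\leqslant n-1$, and $h_i$ is applied to a vector of $X_{n-1}$, which it preserves. Hence $a_w*v=w$ as well.

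Choose $r=\sum g_i\otimes w_i\in R_n$, with $g_i\in H$ and $w_i\in X_n$, such that $\lambda(r)\neq0$. The vector $w=\sum g_iw_i$ lies in $X_{n-1}$. Put $a=\sum g_ia_{w_i}-a_w$, so that $av=0$. Both $w$ and $\lambda(r)$ are fixed by $\gamma$. Computing in $Q$, we get
\[
a*v=\gamma\Bigl(\sum g_i\bigl(w_i-\varepsilon(w_i)\bigr)\Bigr)-w=\gamma\bigl(w-\lambda(r)\bigr)-w=-\lambda(r).\qedhere
\]
\end{proof}

\begin{lemm}\label{socle}
Suppose that the irreducible subrepresentations of $Q$ are all supersingular. Let $y\in\Omega$ lie in the $G$-span of each $\iota_\rho(\rho)$, and let $C\subset\Omega$ be finite-dimensional. After finitely many modifications trivial on $W+C$, the irreducible subrepresentations of $Q$ are still supersingular, and each of them contains the image $\bar y$ of $y$.

Moreover, these two properties are preserved by every further modification trivial on $W$ and on a large enough finite-dimensional subspace.
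\end{lemm}

\begin{proof}
By Lemma \ref{ns}(2), supersingularity of the irreducible subrepresentations depends only on the action of finitely many elements of $G$ on $Q^{I_1}$. So we may enlarge $C$ to ensure that it is preserved. If $\bar y=0$, there is nothing more to prove. Otherwise, enlarge $C$ so that it contains the $\iota_\rho(\rho)$, and so that their $G$-spans keep containing $y$.

Let $\Sigma\subset Q$ be a semisimple subrepresentation with the following property:
\begin{equation}\label{star}
\text{every irreducible subrepresentation of $Q$ lies in $\Sigma$ or contains $\bar y$.}
\end{equation}
For instance, $\Sigma$ could be the socle of $Q$, which has finite length. Suppose that $\Sigma=V\oplus\Sigma'$ with $V$ irreducible. We construct a modification after which $\Sigma'$ satisfies \eqref{star}. Induction on the length of $\Sigma$ then gives the first assertion.

Apply Lemma \ref{witness}, with $V_1=V$. At most one irreducible subrepresentation of $Q$ contains $\bar y$. If there is one, fix an isomorphism $f_0$ onto it from the relevant $V_j$, and an element of $k[G]$ sending $f_0(v_j)$ to $\bar y$. Enlarge $C$ so that this identity is preserved, together with the action of $\mathscr A$ on $Q^{I_1}$. Now apply Lemma \ref{hit} with $v=v_1$ and $Y=\Sigma'$, and let $a$ be the element it provides.

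Let $V'\subset Q$ be irreducible for the new action. It contains a non-zero $I_1$-invariant vector. Hence it contains a vector $f(v_j)$, where $f$ is a non-zero morphism for the old action. There are three cases.
\begin{enumerate}
\item If $f(V_j)$ does not lie in $\Sigma$, then $f$ is a multiple of $f_0$. So $V'$ contains $\bar y$.
\item If $f(V_j)$ lies in $\Sigma'$, then $V'$ meets the subrepresentation $\Sigma'$. So $V'$ lies in $\Sigma'$.
\item Otherwise $j=1$ and $f(v)=cv+f'(v)$, with $c\in k^\times$ and $f'\in\Hom_G(V,\Sigma')$. The action on $\Sigma'$ is unchanged, so $a*f'(v)=f'(av)=0$. Thus $V'$ contains $a*v$, which is the image of a non-zero vector of some $\iota_\rho(\rho)$. So $V'$ contains $\bar y$.
\end{enumerate}
This proves \eqref{star} for $\Sigma'$. The last assertion is the same argument with $\Sigma=0$, where only the first case occurs.
\end{proof}

\subsection{}
We can now state the result of this section.

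\begin{prop}\label{extend}
Let $W$ be admissible. For $i$ in a finite set, let $\tau_i$ be a weight, let $\varphi_i:\ind\tau_i\to W$ be a morphism, and let $j_i$ be an embedding of $\ind\tau_i$ in a finitely presented representation $\Pi_i$ generated by a weight. There are admissible representations $W\subset W^+\subset E$ such that:
\begin{enumerate}
\item $W^+/W$ has no supersingular subquotient;
\item $E/W^+$ is zero or irreducible supersingular;
\item each $\varphi_i$ extends along $j_i$ to a morphism $\Pi_i\to E$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma_i$ be a weight generating $\Pi_i$. After conjugation, we may assume that it is a weight of $K_0$ or $K_{-1}$. Let $X$ be the pushout of the $j_i$ along the $\varphi_i$. It contains $W$, and each $\varphi_i$ extends to a morphism $\Pi_i\to X$. Let $y_i\in X$ be the image of $v_{\sigma_i}$. We may discard the $i$ with $y_i=0$, for which $\varphi_i=0$.

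For each $i$ and each weight $\rho$ of $K_0$ or $K_{-1}$, Proposition \ref{connect}(1) embeds $\ind\sigma_i$ in a quotient of $\ind\rho$. Push these embeddings out along the maps $\ind\sigma_i\to X$. We obtain a representation containing $X$, with embeddings $\iota_{\rho,i}$ of $\rho$ whose $G$-spans contain $y_i$.

The existence of the $\iota_{\rho,i}$ and of the extensions $\Pi_i\to X$ is expressed by the equivariance of maps on finitely many weights, together with finitely many identities. By Lemma \ref{embed}, the same data exist in a bi-injective representation $\Omega$ containing $W$.

Let $W^+/W$ be the largest subrepresentation of $\Omega/W$ with no supersingular subquotient, and put $Q=\Omega/W^+$. The irreducible subrepresentations of $Q$ are supersingular. Apply Lemma \ref{socle} to each $y_i$ in turn. Each time, take the modifications trivial on $W^+$, and on a subspace large enough to preserve the above data and the previous steps. In the end, every irreducible subrepresentation of $Q$ is supersingular and contains all the $\bar y_i$.

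Let $E$ be the preimage in $\Omega$ of one of them, or $E=\Omega$ if $Q=0$. It contains the $y_i$, hence the images of the $\Pi_i$.
\end{proof}

\section{The block decomposition}\label{sec7}

\subsection{}
Say that a supersingular representation $\pi$ is \emph{isolated} if $\Ext^1_G(\pi',\pi)=0$ for every irreducible $\pi'$ that is not supersingular.

\begin{prop}\label{link}
Let $\mathscr P$ be a finite set of irreducible representations of $M$, and let $\mathscr S$ be a finite set of isolated supersingular representations of $G$, not both empty. There is a supersingular representation $V$ such that:
\begin{enumerate}
\item each $\psi\in\mathscr P$ is a subquotient of $L^1(V)$;
\item $\Ext^1_G(V,\pi)\neq0$ for each $\pi\in\mathscr S$.
\end{enumerate}
\end{prop}

\begin{proof}
For $i=\psi\in\mathscr P$, let $\varphi_i:\ind\tau_i\to W_i$ be given by Proposition \ref{degree2}. For $i=\pi\in\mathscr S$, put $W_i=\pi$ and choose a weight $\tau_i$ of $K_0$ with a non-zero morphism $\varphi_i:\ind\tau_i\to\pi$. Let $W$ be the direct sum of the $W_i$.

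Fix $i$, and let $\sigma$ be the large weight of $K_0$ with the same character as $\tau_i$. Define $j_i$ as the composite of embeddings
\[
\ind\tau_i\longrightarrow\ind\sigma\xrightarrow{\ \theta^l\ }\ind\sigma\longrightarrow\Pi_i
\]
given by Lemma \ref{free}, Lemma \ref{theta} and Proposition \ref{connect}(2), where $l\geqslant1$. It has two properties.

First, $L^2(j_i)=0$. If $d>2$, this is because $L^2(\theta)=0$. If $d=2$, it is because $L^2(\Pi_i)=0$.

Secondly, suppose that $i=\pi\in\mathscr S$. As $\T$ is nilpotent on $\pi^{I_1}$, we may choose $l$ so large that $f\theta^l=0$ for all $f:\ind\sigma\to\pi$. Then $\varphi_i$ does not extend along $j_i$ to a morphism $\Pi_i\to\pi$.

Let $W^+\subset E$ be given by Proposition \ref{extend}, and put $V=E/W^+$.

Let $i=\psi\in\mathscr P$. By Lemma \ref{ns}(1), the map $L^2(W)\to L^2(W^+)$ is injective. So the image of $L^2(\ind\tau_i)$ in $L^2(W^+)$ has $\psi$ as a subquotient. This image vanishes in $L^2(E)$, because the map $\ind\tau_i\to E$ factors through $j_i$. By the exact sequence
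\[
L^1(V)\longrightarrow L^2(W^+)\longrightarrow L^2(E),
\]
the representation $\psi$ is a subquotient of $L^1(V)$.

Let $i=\pi\in\mathscr S$. Apply Lemma \ref{split} to the quotient of $W^+$ by the other summands of $W$. It shows that the projection $W\to\pi$ extends to a morphism $W^+\to\pi$. This morphism does not extend to $E$, for otherwise $\varphi_i$ would extend to a morphism $\Pi_i\to\pi$. The pushout of $E$ along it is therefore a non-split extension of $V$ by $\pi$.

In either case $V\neq0$, so $V$ is irreducible and supersingular.
\end{proof}

\subsection{}
We now prove Theorem \ref{main}. Let $\pi_1$ and $\pi_2$ be irreducible representations with the same central character. We have to show that they are equivalent.

A supersingular representation that is not isolated is equivalent to a non-supersingular one. So we may assume that each $\pi_i$ is either isolated, or a subquotient of $\Ind_{P^-}^G\psi_i$ for some irreducible $\psi_i$. Apply Proposition \ref{link} to the isolated $\pi_i$ and to the $\psi_i$. The resulting representation $V$ is equivalent to $\pi_i$: directly in the first case, and by Lemma \ref{criterion} in the second. Hence $\pi_1$ and $\pi_2$ are equivalent. \qed

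\subsection{}
For $\GL_2(\Qp)$, the finite blocks also decompose the category of locally admissible representations, that is, of unions of admissible ones. Here nothing of the kind happens.

\begin{coro}
The category of admissible representations of $G$ on which $Z$ acts by $\zeta$ is indecomposable. So is the corresponding category of locally admissible representations.
\end{coro}

\begin{proof}
A non-zero direct factor contains an irreducible representation, hence its whole equivalence class. By Theorem \ref{main}, a complementary factor contains no irreducible representation, so it is zero.
\end{proof}

\end{document}
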